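\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{fullpage}
\newcommand{\II}{I\! I}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Kl}{Kl}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

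\begin{document}
\title{Reflective automorphic forms and heights of divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The height of a rational quadratic divisor is the denominator of the corresponding reflection, so that reflective divisors have height $1$. We show that a nonconstant meromorphic automorphic form with rational quadratic divisors on a primitive even lattice of signature $(n,2)$, $n\geq 3$, and level $N$ has a zero or pole of height $\gg_\varepsilon nN^{1/2-\varepsilon}$. The exponents of $n$ and $N$ are optimal. For each bound on the height there are only finitely many such lattices, and the forms on them are finitely generated up to constants.
\end{abstract}
\maketitle

\section{Introduction}
Let $L$ be an even lattice of signature $(n,2)$, $n\geq 3$, with quadratic form $Q(x)=x^2/2$, dual lattice $L'$ and level $N$. By an automorphic form on $L$ we mean a nonzero meromorphic automorphic form on the Hermitian symmetric domain of $L$, of any weight and with a multiplier system of finite order, for some subgroup of finite index in $O(L)^+$. We call it special if all its zeros and poles lie on rational quadratic divisors $\lambda^\perp$. The basic examples are Borcherds' automorphic products (see \cite{Bor98}).

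A special form is reflective if the reflection $\sigma_\lambda$ preserves $L$ for every component $\lambda^\perp$ of its divisor. Gritsenko and Nikulin conjectured that up to scaling only finitely many lattices carry a nonconstant holomorphic reflective form (see \cite{GN98}, Conjecture 2.2.1). Building on Scheithauer's work \cite{Sch06,Sch17}, Dittmann proved this for lattices of squarefree level that split $\II_{1,1}\oplus\II_{1,1}(N)$ (see \cite{Dit19}, Theorem 1.1), and Wang proved it for lattices that split $\II_{1,1}\oplus\II_{1,1}$ (see \cite{Wan23}). For arbitrary lattices with $n\geq4$, Ma obtained finiteness when the vanishing orders are bounded in proportion to the weight (see \cite{Ma18}). Recently Li and Wang treated bounded vanishing orders for all $n\geq3$ and showed that the forms themselves are then finite in number, provided that they are modular under the reflections in their zeros (see \cite{LW26}).

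Here we determine how far from reflective a special form has to be. The \emph{height} $h(\lambda^\perp)$ is the smallest positive integer $h$ with
\[
h\,\sigma_\lambda(L)\subset L,
\]
and the height $h(\Psi)$ of a special form $\Psi$ is the supremum of the heights of its zeros and poles. So $\Psi$ is reflective if and only if $h(\Psi)\leq 1$. Heights do not change under scaling. We may therefore suppose that $L$ is primitive, i.e.\ that $Q(L)$ generates $\Z$. We write $\sigma_0(N)$ for the number of divisors of $N$.

\begin{theorem}\label{thm1}
There is an absolute and effectively computable constant $C>0$ with the following property. If $L$ is a primitive even lattice of signature $(n,2)$, $n\geq3$, and level $N$, then every nonconstant special form $\Psi$ on $L$ satisfies
\[
h(\Psi)\geq C\,\frac{n\sqrt N}{\sigma_0(N)^{36}}.
\]
In particular $h(\Psi)\gg_\varepsilon nN^{1/2-\varepsilon}$ for every $\varepsilon>0$.
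\end{theorem}

There is no condition on the level, on hyperbolic planes, on the modular group, on the weight or on the multiplicities. The proof also gives the following.

\begin{theorem}\label{thm2}
Let $h\geq1$. Up to scaling, only finitely many lattices of signature $(n,2)$ with $n\geq3$ carry a nonconstant special form of height at most $h$. On each of them the special forms of height at most $h$, for all modular groups together and modulo constants, form a finitely generated group, and the holomorphic ones form a finitely generated monoid.
\end{theorem}

The case $h=1$ contains the conjecture of Gritsenko and Nikulin, also for meromorphic forms, and the finiteness statements quoted above.

We outline the proof. A special divisor gives a Poincar\'e series $g$ of weight $1+n/2$. If the divisor belongs to an automorphic form, then $g$ need not vanish, but by Bruinier's work its Kudla--Millson lift does. We deduce that certain sums of Fourier coefficients of $g$ along rays are zero. Petersson's formula then turns the multiplicities of the divisor into a fixed vector of an operator $\cT$ on a union of $p$-adic quadrics. This operator is built from Kloosterman sums, Bessel functions and $p$-adic Fourier transforms. Vectors of small height lie in thin $p$-adic boxes, between which the Fourier transform is small. Combining this with a large sieve inequality we find that $\cT$ is compact, and that its norm is less than $1$ if the height is below the bound of Theorem \ref{thm1}.

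The next result shows that the bound is sharp, and what replaces it for squarefree level. Let $N_*$ be the smallest positive integer with $N\mid N_*^2$.

\begin{theorem}\label{thm3}
Let $L$ be an even lattice of signature $(n,2)$, $n\geq3$, and level $N$.
\begin{enumerate}
\item There is a nonconstant holomorphic special form on $L$ of height at most $2\lceil (n+2)/24\rceil N_*$.
\item Suppose that $N$ is squarefree and let $N_0$ be the product of the primes $p$ for which the $p$-rank $n_p$ of $L'/L$ satisfies $2\leq n_p\leq n$. Then every nonconstant holomorphic special form $\Psi$ on $L$ satisfies
\[
h(\Psi)\geq\frac{n-2}{24}\prod_{p\mid N_0}\frac{p+1}{3}.
\]
\end{enumerate}
\end{theorem}

Thus Theorem \ref{thm1} is optimal up to a factor $O_\varepsilon(N^\varepsilon)$ for every primitive lattice whose level is a square, for example for $\II_{1,1}\oplus\II_{1,1}\oplus\langle 2m^2\rangle^{n-2}$. The lattices considered in \cite{Dit19} have $N_0=N$, so for them the smallest height of a nonconstant holomorphic special form is $nN$ up to such a factor. We do not determine the smallest height for every individual lattice, and our constant $C$ is too small to be used for a classification. The condition $n\geq3$ is needed, since $\Delta(\tau_1)\Delta(\tau_2)$ is a form without zeros on every sublattice of finite index in $\II_{1,1}\oplus\II_{1,1}$.

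The paper is organized in the following way. Section 2 describes special divisors by functions on $p$-adic quadrics. In Section 3 we compute the sums of coefficients of Poincar\'e series along rays, and in Section 4 we show that they vanish. Section 5 contains the large sieve inequality. Theorems \ref{thm1} and \ref{thm2} are proved in Section 6 and Theorem \ref{thm3} in Section 7.

\section{Lattices and divisors}
In this section $L$ is an integral lattice of signature $(n,2)$, $n\geq3$, which need not be even. We put $V=L\otimes\Q$ and $L_p=L\otimes\Z_p$. We write $E$ for the exponent of $L'/L$ and $\ord(x)$ for the order of $x$ in $L'/L$. By the norm of $x$ we mean $Q(x)$.

Let $x\in L'$ be primitive and of positive norm. Then $(x,L)=\Z$, so $h\sigma_x(L)\subset L$ holds if and only if $hx/Q(x)\in L$, i.e.\ if and only if $h/Q(x)\in\ord(x)\Z$. Hence
\begin{equation}\label{eqn:height}
\ord(x)Q(x)\leq h(x^\perp).
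\end{equation}
We call $L$ \emph{normalized} if every $L_p$ has an orthogonal basis containing a vector $b$ with $b^2\in\Z_p^*$.

\begin{lemma}\label{lem:normalized}
Let $L$ be a primitive even lattice of level $N$. There is a lattice $L_1$ with $2L\subset L_1\subset L$ such that $L_1(1/2)$ is normalized and the exponent of its discriminant group is $N$, $N/2$ or $N/4$. Heights for $L_1$ are at most twice the heights for $L$.
\end{lemma}
\begin{proof}
Nothing has to be changed at odd primes. Over $\Z_2$ the lattice is an orthogonal sum of lattices $\langle 2^{a+1}u\rangle$ with a unit $u$, which have level $2^{a+2}$, and of lattices $\II_{1,1}(2^a)$ and $A_2(2^a)$, which have level $2^a$. Here $a\geq0$, and $a=0$ occurs by primitivity. We replace each binary summand by the span of the sum and the difference of its standard basis vectors. After scaling by $1/2$, each summand has become an orthogonal sum of lattices $\langle 2^au\rangle$. Finally $h\sigma(L)\subset L$ implies $2h\sigma(L_1)\subset 2L\subset L_1$.
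\end{proof}

Let $G=\Spin(V)$, let $G_p$ be the stabilizer of $L_p$ in $G(\Q_p)$ and put $\hat G=\prod_pG_p$. If $p\nmid 2E$, then $L_p$ splits two hyperbolic planes. For each $t\in\Z_p$ the primitive vectors of norm $t$ in $L_p$ then form one nonempty orbit under Eichler transvections, and hence under $G_p$.

For $t\in\Q_{>0}$ let $Y_t$ be the set of primitive vectors of norm $t$ in $L'$, and let $\hat Y_t$ be the set of $(x_p)\in\prod_pL_p'$ such that every $x_p$ is primitive of norm $t$.

\begin{lemma}\label{lem:orbits}
Let $G_1$ be an open subgroup of $\hat G$. Then its orbits on $\hat Y_t$ are open, and each of them meets $Y_t$ in exactly one orbit of $G(\Q)\cap G_1$. In particular $Y_t$ is dense in $\hat Y_t$.
\end{lemma}
\begin{proof}
The orbits are open because $G_1$ contains almost all $G_p$ and the local orbit maps are submersions. As $V$ is isotropic, it contains a vector $x$ of norm $t$. The space $x^\perp$ is indefinite of dimension at least $4$, so its spinor norm is surjective over $\Q$ and over every $\Q_p$. By Witt's theorem and the remark above, $G(\Q)$ and $G(\A_f)$ are transitive on the rational and the finite adelic vectors of norm $t$. Strong approximation (see \cite{PR94}, Theorem 7.12) holds for $G$ and for the stabilizer $H=\Spin(x^\perp)$. From $G(\A_f)=G_1G(\Q)$ we see that every orbit contains a rational vector. Suppose that $\gamma x=gx$ with $\gamma\in G(\Q)$ and $g\in G_1$. Then $\gamma^{-1}g\in \delta(G_1\cap H(\A_f))$ for some $\delta\in H(\Q)$, and $\gamma\delta\in G(\Q)\cap G_1$ sends $x$ to $\gamma x$.
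\end{proof}

Fix $h\geq1$. A special form $\Psi$ gives a function $m$ on $\bigcup_tY_t$, where $m(x)$ is the multiplicity of $x^\perp$ in the divisor of $\Psi$. By the Koecher principle $m$ determines $\Psi$ up to a constant. Let $\cD$ be the $\Q$-vector space spanned by these functions for all $\Psi$ of height at most $h$. By \eqref{eqn:height} its elements vanish unless $\ord(x)Q(x)\leq h$.

The group $G$ is $\Q$-isotropic and has real rank $2$. Therefore every subgroup of finite index in $G(\Q)\cap\hat G$ is a congruence subgroup: the congruence kernel is central by \cite{Rag76,Rag86} and then trivial by \cite{PrR96}. Lemma \ref{lem:orbits} now shows that every $m\in\cD$ extends uniquely to a locally constant function on the sets $\hat Y_t$, which is fixed by an open subgroup of $\hat G$. The dense subgroup $G(\Q)\cap\hat G$ preserves $\cD$, hence so does $\hat G$. The averages over the groups $G_p$ are commuting projections of $\cD$. We obtain
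\begin{equation}\label{eqn:decomposition}
\cD=\bigoplus_{S_1}\cD(S_1),
\end{equation}
where $S_1$ runs through the finite sets of primes not dividing $2E$. Here $\cD(S_1)$ consists of the functions whose average over $G_p$ is zero for all $p\in S_1$ and which are fixed by $G_p$ for all other $p\nmid 2E$.

Given $S_1$, let $S$ be its union with the set of primes dividing $2E$. A subscript $S$ denotes the product of the completions at the primes in $S$. We call $x\in L_S'$ primitive if all its components are. For positive $t\in\frac{1}{2E}\Z$ put
\[
X_t=\{x\in L_S' : x\text{ is primitive},\ Q(x)=t,\ \ord(x)t\leq h\},\qquad X=\bigcup_tX_t.
\]
The set $X$ is compact, and we regard the elements of $\cD(S_1)$ as locally constant functions on $X$.

\section{Poincar\'e series}
Let $M$ be an even lattice of signature $(n,2)$, $n\geq 3$, in $V$ and put $k=1+n/2$. We write $e(z)=\exp(2\pi iz)$ and normalize the Weil representation $\rho_M$ of $\Mp_2(\Z)$ on $\C[M'/M]$ as in \cite{Bor98}, so that $\rho_M(T)\e_\gamma=e(Q(\gamma))\e_\gamma$. A \emph{principal part} is a finite family $\varphi=(\varphi_t)_{t>0}$ of even functions $\varphi_t\colon M'/M\to\Q$ such that $\varphi_t(\gamma)=0$ unless $Q(\gamma)=t \bmod 1$. It defines a divisor and a cusp form of weight $k$ for $\rho_M$, namely
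\[
Z(\varphi)=\frac12\sum_{\substack{x\in M'\\ Q(x)>0}}\varphi_{Q(x)}(x)\,x^\perp,\qquad
g_\varphi=\frac14\sum_{A\in\langle T\rangle\backslash\Mp_2(\Z)}\Big(\sum_{t,\gamma}t^{n/2}\varphi_t(\gamma)e(t\tau)\e_\gamma\Big)\Big|_kA.
\]
Let $b(s,\gamma)$ be the Fourier coefficients of $g_\varphi$. For fixed $s$ and $\varphi$ we have
\begin{equation}\label{eqn:Deligne}
b(j^2s,\gamma)\ll_\varepsilon j^{n/2+\varepsilon}\qquad (j\in\N).
\end{equation}
For integral $k$ this is Deligne's bound (see \cite{Del74}). For half-integral $k\geq5/2$ it follows from Deligne's bound for the Shimura lifts of the components of $g_\varphi$, which are cusp forms of weight $n+1$ (see \cite{Shm73} and \cite{Cip83}).

Let $S$ be a finite set of primes containing those that divide $2|M'/M|$. Let $\N_S$ be the set of positive integers with all prime factors in $S$, let $\N^S$ be the set of those with no prime factor in $S$, and let $U\subset\Q_{>0}$ be the group generated by $\N_S$. We denote by $\cV$ the set of $y\in V_S$ such that $Q(y)$ is a positive element of $\Z[1/S]$. Each $y\in\cV$ has a unique multiple $uy$ with $u\in U$ that is primitive in $M_S'$. By Lemma \ref{lem:orbits} this multiple is a limit of primitive vectors of $M'$ of the same norm. For $y\in\cV$ we define
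\[
B_\varphi(y)=\begin{cases}Q(y)^{-n/2}\,b(Q(y),y+M_S)&\text{ if }y\in M_S',\\ 0&\text{ otherwise,}\end{cases}
\qquad R_\varphi(y)=\sum_{u\in U}B_\varphi(uy).
\]
The series converges absolutely, because $B_\varphi(jy)\ll j^{-n/2+\varepsilon}$ by \eqref{eqn:Deligne}. We may view the $\varphi_t$ as functions on $V_S$. Then $\varphi$ is also a principal part for $\ell M$ with $\ell\in\N_S$, and $Z(\varphi)$ and $B_\varphi$ do not depend on $\ell$.

Let $\psi$ be the character of $\Q_S/\Z_S$ that agrees with $e$ on $\Z[1/S]$ and let $dx$ be the self-dual measure on $V_S$. The quadric $Q(x)=t$ carries the invariant measure $d_tx$ defined by
\[
\int\phi(x)\,d_tx=\lim_q\ q\int_{Q(x)\in t+q\Z_S}\phi(x)\,dx,
\]
where $q\in\N_S$ becomes more and more divisible. We write $\vol$ and $\vol_t$ for the corresponding volumes. For $c\in\N^S$ let $e_c$ be the character $r\mapsto e(r/c)$ of $\Z/c\Z=\Z[1/S]/c\Z[1/S]$. We put
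\[
\Kl(t,s;c)=\sum_{a\in(\Z/c\Z)^*}\epsilon(a,c)\,e_c(at+\bar as),\qquad \epsilon(a,c)=c^{-k}\sum_{x\in M/cM}e_c(-aQ(x)),
\]
where $\bar a$ is the inverse of $a$. The Gauss sums $\epsilon(a,c)$ have absolute value $1$ and depend only on $M\otimes\Z[1/S]$. Finally, for $w\in U$ let
\[
\cK_{w,c}(t,s)=\frac{2\pi}{c}\Kl(t,w^2s;c)\,J_{n/2}\Big(\frac{4\pi w\sqrt{st}}{c}\Big).
\]

\begin{proposition}\label{prop:formula}
Let $y\in\cV$ and $s=Q(y)$. Then
\[
R_\varphi(y)=\sum_{u\in U}\varphi_{u^2s}(uy)-\sum_{w\in U}w^{-n/2}\sum_{c\in\N^S}\sum_t(t/s)^{n/4}\,\cK_{w,c}(t,s)\int\varphi_t(x)\,\psi\big(w(x,y)/c\big)\,d_tx,
\]
and the series converges absolutely.
\end{proposition}
\begin{proof}
First let $y\in M'$. We insert Shintani's formula for $\rho_M$ into the Fourier expansion of the Poincar\'e series (see \cite{Bru02}, Proposition 1.1 and Theorem 1.4). The roots of unity combine to $i^{-k}e((n-2)/8)=-1$ and we get
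\begin{equation}\label{eqn:Petersson}
B_\varphi(y)=\varphi_s(y)-2\pi\sum_t(t/s)^{n/4}\sum_{d\geq1}H_d(t,y)\,J_{n/2}(4\pi\sqrt{st}/d)
\end{equation}
with
\[
H_d(t,y)=\frac{d^{-k-1}}{\sqrt{|M'/M|}}\sum_{a\in(\Z/d\Z)^*}\ \sum_{x\in M'/dM}\varphi_t(x)\,e\Big(\frac{a(t-Q(x))+(x,y)}{d}\Big).
\]
Up to roots of unity, $dH_d(t,y)$ is a sum of at most $d$ values of functions $\rho_M(A)^{-1}\varphi_t$. Since $\rho_M$ is unitary, $H_d(t,y)$ is bounded independently of $d$ and $y$.

Write $d=qc$ with $q\in\N_S$ and $c\in\N^S$. We split both sums by the Chinese remainder theorem and complete the square modulo $c$. As $\vol(qM_S)=q^{-2k}|M'/M|^{-1/2}$, the result is
\begin{equation}\label{eqn:split}
H_d(t,y)=q^{n/2}\,\frac{\Kl(t,s/q^2;c)}{c}\sum_\xi\int_{V_S}\varphi_t(x)\,\psi\Big(\xi(t-Q(x))+\frac{(x,y)}{qc}\Big)dx,
\end{equation}
where $\xi$ runs through the elements of order $q$ in $\Q_S/\Z_S$. By continuity of each term, \eqref{eqn:Petersson} holds with \eqref{eqn:split} for all $y\in\cV\cap M_S'$. If $y\notin M_S'$, then translating $x$ by $qM_S$ shows that the integrals in \eqref{eqn:split} vanish. So the formula holds on all of $\cV$.

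Now we replace $y$ by $uy$ and sum over $u\in U$. The $u$ that contribute have bounded denominator. From $|J_{n/2}(r)|\leq\min(1,r^{n/2})$ we see that the absolute values of the terms for a given $u$ add up to $O(u^{1-n/2})$. The sum of these bounds is finite because $n>2$ and $S$ is finite. We may therefore collect the terms with given $c$ and $w=u/q$. Their dependence on $q$ is only through $\xi$, which then runs through all of $\Q_S/\Z_S$. The sum of $\psi(\xi r)$ over $\xi\in q^{-1}\Z_S/\Z_S$ is $q$ for $r\in q\Z_S$ and $0$ for the other $r\in\Z_S$. Hence the sum over $\xi$ produces the measure $d_tx$.
\end{proof}

We return to the notation at the end of Section 2. For $m\in\cD(S_1)$ and $x\in X$ let
\[
m^*(x)=\sum_{j\in\N^S}\mu(j)m(jx),
\]
where $\mu$ is the M\"obius function and functions on $X$ are extended by zero. Then $m(x)=\sum_{j\in\N^S}m^*(jx)$, and the average of $m^*$ over $G_p$ vanishes for $p\in S_1$.

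\begin{lemma}\label{lem:principal}
For $m\in\cD(S_1)$ there are $\ell\in\N_S$ and a principal part $\varphi$ for $M=\ell L$ such that $\varphi_{Q(x)}(x)=m^*(x)$ for all $x\in\cV$. The multiplicities of $Z(\varphi)$ are given by $m$.
\end{lemma}
\begin{proof}
On each quadric $m^*$ is locally constant with compact support, and it is nonzero on only finitely many of them. So there is an even $\ell\in\N_S$ such that $m^*$ has the same value at any two points of equal norm that are congruent modulo $\ell L_S$. Put $\varphi_t(\gamma)=m^*(x)$ if the coset $\gamma$ contains a point $x\in X_t$, and $\varphi_t(\gamma)=0$ otherwise. For primitive $x\in L'$ the multiplicity of $x^\perp$ in $Z(\varphi)$ is the sum of $m^*$ over the positive multiples of $x$ in $M'$. Only the multiples $jx$ with $j\in\N^S$ can lie in $X$, so this sum is $m(x)$.
\end{proof}

\section{The Kudla--Millson lift}
We keep $M$ and $S$ as in Section 3. We write $v=\Im\tau$ and $d^*\tau$ for the hyperbolic measure, and we view the points of the symmetric domain as negative definite planes $Z\subset V\otimes\R$. The Kudla--Millson lift of a cusp form $g$ of weight $k$ for $\rho_M$ is the $(1,1)$-form
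\[
\Lambda(g)=\int_{\SL_2(\Z)\backslash\H}\ \sum_{x\in M'}\varphi_{KM}(x,\tau,Z)\,\overline{g_{x+M}(\tau)}\,v^k\,d^*\tau
\]
(see \cite{BF04}). A line $\R y\subset Z^\perp$ determines a complex tangent line at $Z$. On it $\varphi_{KM}$ is a fixed nonzero multiple of
\begin{equation}\label{eqn:KM}
\Big(x_y^2-\frac{1}{4\pi v}\Big)\,v\,e\big(Q(x_{Z^\perp})\tau+Q(x_Z)\bar\tau\big),
\end{equation}
where the subscripts denote orthogonal projections. We need the following results of Bruinier and of Bruinier and Funke.

\begin{theorem}[see \cite{Bru02}, \cite{BF04} and \cite{Bru14}, Section 4]\label{thm:Bruinier}
Let $\varphi$ be a principal part for $M$.
\begin{enumerate}
\item If $g_\varphi=0$, then $\sum_{t,\gamma}\varphi_t(\gamma)e(-t\tau)\e_\gamma$ is the polar part of a weakly holomorphic modular form of weight $1-n/2$ for $\bar\rho_M$.
\item If $\varphi$ is integral and $Z(\varphi)$ is the divisor of an automorphic form for the discriminant kernel of $M$, then $\Lambda(g_\varphi)=0$.
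\item Suppose that $\Lambda(g_\varphi)=0$. Let $z\in M$ be primitive and isotropic and let $z'\in M'$ with $(z,z')=1$. Then for every $\lambda\in V$ of positive norm orthogonal to $z$ and $z'$ we have
\[
\sum_{a\geq1}\frac1a\sum_{x\in (M'\cap(\lambda/a+\Q z))/\Z z}e\big(a(x,z')\big)B_\varphi(x)=0.
\]
\end{enumerate}
\end{theorem}

We indicate where these statements are found. By \cite{BF04}, Proposition 3.5, the form $g_\varphi$ is a nonzero multiple of $\xi_{1-n/2}(F)$, where $F$ is the harmonic Maass form with the polar part in (1). This gives (1). In the situation of (2), the regularized lift of $F$ is a multiple of the logarithm of the Petersson norm of the automorphic form, up to an additive constant (\cite{Bru02}, Theorem 4.23). So $\Lambda(g_\varphi)$ is a multiple of the K\"ahler form (\cite{BF04}, Theorem 1.2). The multiple is zero, since the trace of \eqref{eqn:KM} arises from the Siegel kernel by the raising operator. Statement (3) is the vanishing of the coefficient of index $\lambda$ in the Fourier expansion of the lift (\cite{Bru02}, Theorem 5.9).

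The sums \eqref{eqn:ray} below are special values of Dirichlet series of symmetric square type. Metzler related such values to cycle integrals of the lift and used them to prove a converse theorem for lattices that split a hyperbolic plane (see \cite{Met25}). We need their vanishing for all lattices and all rays, including $n=3$, and give a full proof.

\begin{proposition}\label{prop:vanishing}
If $Z(\varphi)$ is a rational multiple of the divisor of an automorphic form, then $R_\varphi=0$ on $\cV$.
\end{proposition}
\begin{proof}
The divisor $Z(\varphi)$ is invariant under the discriminant kernel. After multiplying finitely many translates of the automorphic form, taking a power and scaling $\varphi$, we can apply Theorem \ref{thm:Bruinier}(2). So $\Lambda(g)=0$ for $g=g_\varphi$. We write $B=B_\varphi$ and claim that
\begin{equation}\label{eqn:ray}
\sum_{j\geq1}B(jy)=0
\end{equation}
for every primitive $y\in M'$ of positive norm.

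Suppose first that $y$ is orthogonal to a primitive isotropic vector $z\in M$, and choose $z'$ as above. We write the elements of $P=M'\cap(\Q y+\Q z)$ as $x=j(x)\lambda_0+(x,z')z$, where $\lambda_0$ is orthogonal to $z$ and $z'$, the map $j\colon P\to\Z$ is onto and $j(y)>0$. Put $\theta=(y,z')/j(y)$. We multiply the relation of Theorem \ref{thm:Bruinier}(3) for $\lambda=r\lambda_0$ by $re(-r\theta)$ and average over $1\leq r\leq r_0$. This gives
\[
\sum_{\substack{x\in P/\Z z\\ j(x)>0}}B(x)\cdot\frac{j(x)}{r_0}\sum_{1\leq a\leq r_0/j(x)}e\big(a((x,z')-j(x)\theta)\big)=0.
\]
The factor of $B(x)$ has absolute value at most $1$. For $r_0\to\infty$ it tends to $1$ if $(x,z')=j(x)\theta\bmod 1$, i.e.\ if the class of $x$ has a representative in $\Q y$, and to $0$ otherwise. Since $B(x)\ll j(x)^{-n/2+\varepsilon}$ by \eqref{eqn:Deligne}, dominated convergence gives \eqref{eqn:ray}.

Otherwise $K=M\cap y^\perp$ is anisotropic, and $n=3$ by Meyer's theorem. We regard $g$ as a form for the sublattice $K_1\oplus K$ with $K_1=M\cap\Q y$. Let
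\[
\vartheta(\tau)=\sum_{x\in K_1'}\Big(x^2-\frac1{4\pi v}\Big)e(Q(x)\tau)\e_x,\qquad
\Theta(\tau,Z)=v\sum_{x\in K'}e\big(Q(x_{Z^\perp})\tau+Q(x_Z)\bar\tau\big)\e_x.
\]
These functions have weights $5/2$ and $0$. By \eqref{eqn:KM} the Petersson product of $\vartheta\otimes\Theta(\cdot,Z)$ with $g$ vanishes for all $Z$ orthogonal to $y$. The quotient of this set of $Z$ by the discriminant kernel of $K$ is compact. If $I(\tau)$ is the mean value of $\Theta(\tau,Z)$ over it, then $\vartheta\otimes I$ is also orthogonal to $g$. We have $I=v\e_0+o(1)$ for $v\to\infty$. Moreover $I$ is harmonic, because in signature $(2,2)$ the Laplacians of $\Theta$ in $\tau$ and in $Z$ are proportional (see \cite{Shn75}, Lemma 1.5).

We compare $I$ with the Eisenstein series $\mathcal{E}(\tau,s)=\sum_{A\in\pm\langle T\rangle\backslash\SL_2(\Z)}(v^s\e_0)|_0A$. Let $\mathfrak{w}$ be an invariant vector of $\rho_K$. Then $\langle I,\mathfrak{w}\rangle$ is a harmonic function on $\SL_2(\Z)\backslash\H$ of the form $\langle\e_0,\mathfrak{w}\rangle v+o(1)$. By the maximum principle it vanishes, and so does $\langle\e_0,\mathfrak{w}\rangle$. Thus $I$ and $\mathcal{E}$ are orthogonal to all invariant vectors. At $s=1$ the series $\mathcal{E}$ has at most a simple pole with constant residue. The residue is an invariant vector and hence zero. Now $\mathcal{E}(\tau,1)-I(\tau)$ is modular, harmonic and bounded, so it is a constant invariant vector and therefore zero. For $s>1$, unfolding gives
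\[
\int_{\SL_2(\Z)\backslash\H}\langle\vartheta\otimes \mathcal{E}(\cdot,s),g\rangle v^{5/2}d^*\tau=\frac{s\,\Gamma(s+1/2)}{\pi}\sum_{j\geq1}\frac{\overline{b(Q(jy),jy)}}{(4\pi Q(jy))^{s+1/2}}.
\]
By \eqref{eqn:Deligne} we may let $s\to1$, and \eqref{eqn:ray} follows.

By approximation \eqref{eqn:ray} holds for every $y\in\cV$ that is primitive in $M'_S$. Since $R_\varphi(uy)=R_\varphi(y)$ for $u\in U$, this means that $\sum_{j\in\N^S}R_\varphi(jy)=0$ for all $y\in\cV$. We have $R_\varphi(jy)\ll j^{-n/2+\varepsilon}$ for $j\in\N^S$, so M\"obius inversion is allowed and gives
\[
R_\varphi(y)=\sum_{i\in\N^S}\mu(i)\sum_{j\in\N^S}R_\varphi(jiy)=0.\qedhere
\]
\end{proof}

\section{A large sieve inequality}
The following is a variant, with coefficients in a Hilbert space, of the large sieve inequalities for Kloosterman sums and cusp forms of Deshouillers and Iwaniec (see \cite{DI82}). Petersson's formula has been used to prove linear independence before, for example by VanderKam for Hecke operators (see \cite{Van00}). In this section and the next, all implied constants are absolute and effective.

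\begin{proposition}\label{prop:sieve}
Let $w,q,q'\in U$ and $t_0,s_0>0$. Let $(\Phi_t)$ and $(\Phi'_s)$ be finite families of vectors in two Hilbert spaces, indexed by elements $t\in(0,t_0]$ and $s\in(0,s_0]$ of $\Z[1/S]$. Suppose that $\Phi_{t_1}\perp\Phi_{t_2}$ unless $t_1-t_2\in q\Z$, and that $\Phi'_{s_1}\perp\Phi'_{s_2}$ unless $s_1-s_2\in q'\Z$. Let $A_c$ be operators of norm at most $1$ from the first space to the second. Then
\[
\Big|\sum_{c\in\N^S}\sum_{t,s}\cK_{w,c}(t,s)\langle A_c\Phi_t,\Phi'_s\rangle\Big|^2\ll\frac{\Xi}{w^2qq'}\sum_t\|\Phi_t\|^2\sum_s\|\Phi'_s\|^2,
\]
where
\[
\Xi=\Big(\frac{w^2q't_0}{n}+\delta\Big)\Big(\frac{w^2qs_0}{n}+\delta\Big),\qquad \delta=\min\Big(1,\frac{w^2t_0s_0}{n^2}\Big)^{1/8}.
\]
\end{proposition}
\begin{proof}
Put $\phi_t(\tau)=(4\pi t)^{n/4}\Gamma(n/2)^{-1/2}e(t\tau)$ and
\[
F(\tau)=v^{k/2}\Big\|\sum_t\phi_t(\tau)\Phi_t\Big\|,\qquad F'(\tau)=v^{k/2}\Big\|\sum_s\phi_s(\tau)\Phi'_s\Big\|.
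\]
By orthogonality, $F$ does not change if each $\Phi_t$ is multiplied by a number of absolute value $1$ that depends only on $t \bmod q\Z$. In particular $F$ has period $1/q$. The same holds for $F'$ and $q'$.

For $a\in(\Z/c\Z)^*$ choose integers $d=aq\bmod c$ and $d'=\bar aw^2q'\bmod c$. Each of $d$ and $d'$ runs once through $(\Z/c\Z)^*$ when $a$ does. Let $\theta=d/(cq)$ and $\theta'=d'/(cq')$. Then $e_c(at)/e(t\theta)$ depends only on $t\bmod q\Z$, and $e_c(\bar aw^2s)/e(s\theta')$ depends only on $s\bmod q'\Z$. Define an isometry $\gamma=\gamma_{c,a}$ of $\H$ by
\[
\gamma\tau=\theta-\frac{w^2}{c^2(\tau+\theta')}.
\]
The integral representation of the Bessel function that underlies Petersson's formula gives
\[
\int_\H\Big(\frac{c(\tau+\theta')}{w}\Big)^{-k}\phi_t(\gamma\tau)\overline{\phi_s(\tau)}\,v^kd^*\tau=i^{-k}\,\frac{2\pi w}{c}\,J_{n/2}\Big(\frac{4\pi w\sqrt{st}}c\Big)e(t\theta+s\theta'),
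\]
where we integrate over $\Re\tau$ first. Hence the sum to be estimated has absolute value at most
\[
\frac1w\sum_{c,a}\int_\H F(\gamma\tau)F'(\tau)\,d^*\tau .
\]
Let $W(v)=\min(1,t_0v/n)^{5/4}$ and $W'(v)=\min(1,s_0v/n)^{5/4}$. By the Cauchy--Schwarz inequality the last expression is at most $w^{-1}\sqrt{I\cdot I'}$ with
\[
I=\sum_{c,a}\int_\H\frac{F(\tau)^2}{W(v)}W'(\Im\gamma^{-1}\tau)\,d^*\tau,\qquad I'=\sum_{c,a}\int_\H\frac{F'(\tau)^2}{W'(v)}W(\Im\gamma\tau)\,d^*\tau.
\]
The periodicity of $F'$ gives
\[
I'\leq\int_{0\leq\Re\tau\leq1/q'}\frac{F'(\tau)^2}{W'(v)}\sum_{\substack{c\geq1,\ d'\in\Z\\ (c,d')=1}}\min\Big(1,\frac{w^2t_0v}{n|c\tau+d'/q'|^2}\Big)^{5/4}d^*\tau.
\]
The lattice $\Z\tau+\Z/q'$ has covolume $v/q'$. If a disc $|z|^2\leq r$ contains at least two pairs $\pm z$ of primitive vectors, then it contains at most $\pi rq'/v$ pairs, because consecutive primitive vectors span disjoint triangles of area at least $v/(2q')$. By partial summation, the inner sum without its largest term is therefore $O(w^2q't_0/n)$. As $|c\tau+d'/q'|\geq v$, the largest term is at most $(w^2t_0/(nv))^\beta$, both for $\beta=0$ and for $\beta=1/8$.

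The integral of $F'^2$ over a period is $q'^{-1}v^k\sum_s|\phi_s(iv)|^2\|\Phi'_s\|^2$. For $0\leq\alpha\leq 11/8$ and $s\leq s_0$ we have
\[
\int_0^\infty|\phi_s(iv)|^2v^{k-2-\alpha}dv=(4\pi s)^\alpha\frac{\Gamma(n/2-\alpha)}{\Gamma(n/2)}\ll(s_0/n)^\alpha,
\]
since $n/2\geq3/2$. Using $1/W'(v)\leq1+(n/(s_0v))^{5/4}$ we obtain
\[
I'\ll\frac1{q'}\Big(\frac{w^2q't_0}{n}+\delta\Big)\sum_s\|\Phi'_s\|^2.
\]
Since $\Im\gamma^{-1}\tau=w^2v/|c\tau-d/q|^2$, the symmetric estimate holds for $I$.
\end{proof}

\section{Automorphic forms of bounded height}
Let $L$ be normalized and let $h$, $S_1$, $S$ and $X$ be as in Section 2. We equip $X$ with the measures $d_tx$. For $w\in U$ we define an operator on $L^2(X)$ by
\[
(\cT_wf)(y)=w^{-n/2}\sum_{c\in\N^S}\sum_t\cK_{w,c}(t,Q(y))\int_{X_t}f(x)\,\psi\big(w(x,y)/c\big)\,d_tx.
\]
Its kernel is locally constant, so it has finite rank. Let $U_1$ be the set of $w\in U$ with $v_p(w)<0$ for all $p\in S_1$.

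\begin{proposition}\label{prop:fixed}
Let $m\in\cD(S_1)$ and $f=Q^{n/4}m^*$. Then $f=\sum_{w\in U_1}\cT_wf$ at every point of $X$.
\end{proposition}
\begin{proof}
Take $\varphi$ from Lemma \ref{lem:principal}. Then $R_\varphi=0$ by Proposition \ref{prop:vanishing}. For $y\in X$ the first sum in Proposition \ref{prop:formula} is $m^*(y)$, because $uy$ is primitive only for $u=1$. Hence $f=\sum_{w\in U}\cT_wf$. If $p\in S_1$ and $v_p(w)\geq0$, then $\psi(w(x,y)/c)$ does not depend on $x_p\in L_p$. Since the average of $f$ over $G_p$ is zero, $\cT_wf=0$ in this case.
\end{proof}

It remains to estimate the operators. We put
\[
\eta=\frac{h}{n\sqrt E}
\]
and use the notation $a^+=\max(a,0)$ and $a^-=\max(-a,0)$. For $p\in S$ let $\omega=v_p(w)$ and $\nu=v_p(E)$. Here and below we suppress $p$ from the notation for local quantities.

\begin{proposition}\label{prop:norm}
We have
\[
\|\cT_w\|\ll(\eta+\eta^{1/4})\,\sigma_0(E)^3\prod_{p\in S}4\,p^{-\omega^-/8-(\omega-\nu)^+/2}.
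\]
\end{proposition}

We prepare the proof. For each $p\in S$ choose an orthogonal basis $b_1,\ldots,b_{n+2}$ of $L_p$ such that the numbers $\nu_j=v_p(b_j^2)$ satisfy $\nu_1=0$ and $\nu_2=\nu$. The \emph{type} $\alpha$ of a vector $x\in L_S'$ with components $\sum_jx_jb_j$ consists of the numbers
\[
\alpha_j=v_p(x_j)^-\quad(j\leq4),\qquad \alpha_j=\nu_j\quad(j\geq5)
\]
for all $p\in S$. We have $0\leq\alpha_j\leq\nu_j$, so there are at most $\sigma_0(E)^3$ types. The set $\Sigma_\alpha$ of primitive vectors of type $\alpha$ lies in the box
\[
L_\alpha=\prod_{p\in S}\bigoplus_jp^{-\alpha_j}\Z_pb_j\subset L_S'.
\]
Fix $w$ and two types $\alpha$ and $\beta$. We define
\begin{gather*}
\kappa_j=\omega+\nu_j-\alpha_j-\beta_j,\qquad r=\min_{j\leq4}(\nu_j-2\alpha_j+\kappa_j^-),\\
q=\frac12\prod_{p\in S}p^r,\qquad L_\alpha^0=\prod_{p\in S}\bigoplus_jp^{\kappa_j^--\alpha_j}\Z_pb_j.
\end{gather*}
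Exchanging $\alpha$ and $\beta$ gives $r'$, $q'$ and $L_\beta^0$. Note that $\kappa_1=\omega$. On $L_\alpha\times L_\beta$ the function $\psi(w(x,y)/c)$ depends only on $x\bmod L_\alpha^0$ and $y\bmod L_\beta^0$. A \emph{$t$-cell} is a nonempty set of the form
\[
\Omega=\{x\in x_0+L_\alpha^0 : Q(x)\in t+q\Z_S\},\qquad x_0\in L_\alpha.
\]

\begin{lemma}\label{lem:cells}
Every $t$-cell satisfies $\vol_t(\Omega\cap\Sigma_\alpha)\leq 2\cdot4^{|S|}q\vol(\Omega)$.
\end{lemma}
\begin{proof}
The sets and measures are products over $S$. So we work at one prime $p$ and prove $\vol_t(\Omega\cap\Sigma_\alpha)\leq4p^r\vol(\Omega)$. We first find a submodule $P\subset L_\alpha^0$ with
\[
(L_\alpha,P)\subset p^r\Z_p,\qquad (x,P)=p^r\Z_p\quad\text{for all }x\in\Sigma_\alpha.
\]
The term $j=1$ in the definition of $r$ is $\omega^-$. If $r=\omega^-$, then we take $P=p^rL_p$. It lies in $L_\alpha^0$ because $\kappa_j^--\alpha_j=\max(-\alpha_j,\beta_j-\nu_j-\omega)\leq\omega^-$, and the second condition holds because $x$ is primitive in $L_p'$. If $r<\omega^-$, then the minimum is attained at an index $j$ with $\alpha_j>0$, since $\alpha_j=0$ implies $\nu_j+\kappa_j^-=\max(\nu_j,\beta_j-\omega)\geq\omega^-$. In this case $v_p(x_j)=-\alpha_j$ on $\Sigma_\alpha$, and we take $P=p^{\kappa_j^--\alpha_j}\Z_pb_j$.

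The cell $\Omega$ is a union of cosets of $P$. By Fubini's theorem it suffices to prove the inequality on each of them, with its own Haar measure. On such a coset $F=2p^{-r}(Q-t)$ is a polynomial of degree at most $2$ with coefficients in $\Z_p$. Let $\varpi=p$ for odd $p$ and $\varpi=4$ for $p=2$. For $x\in\Sigma_\alpha$ and $z\in P$ we have
\[
Q(x+\varpi z)=Q(x)+\varpi p^r\Big(p^{-r}(x,z)+\frac\varpi2\,p^{-r}z^2\Big).
\]
The bracket is a surjective linear form $P\to\Z_p$ plus a polynomial divisible by $p$. By Hensel's lemma the values of $Q$ on $x+\varpi P$ are uniformly distributed in $Q(x)+\varpi p^r\Z_p$. So every coset of $\varpi P$ that meets $\Sigma_\alpha$ satisfies $\vol_t\leq\varpi p^r\vol$. This settles $p=2$. For odd $p$, only the cosets of $pP$ on which $F=0\bmod p$ contribute. If one of them meets $\Sigma_\alpha$, then the formula above shows that $F\bmod p$ is a nonzero polynomial. Its zeros then make up a proportion of at most $2/p$ of the cosets of $pP$.
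\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:norm}]
Let $f,f'\in L^2(X)$ be supported on $\Sigma_\alpha$ and $\Sigma_\beta$. Since $\prod_pp^{\alpha_2}$ divides $\ord(x)$ for $x\in\Sigma_\alpha$, the norms of the vectors in these supports are bounded by
\[
t_0=n\eta\prod_{p\in S}p^{\nu/2-\alpha_2}\quad\text{and}\quad s_0=n\eta\prod_{p\in S}p^{\nu/2-\beta_2}.
\]
Let $\Phi_t\in L^2(L_\alpha)$ be equal to $\vol(\Omega)^{-1}\int_{\Omega}f\,d_tx$ on each $t$-cell $\Omega$ and zero elsewhere. Define $\Phi_s'\in L^2(L_\beta)$ from $f'$ in the same way. The supports of $\Phi_{t_1}$ and $\Phi_{t_2}$ are disjoint unless $t_1-t_2\in q\Z$, and likewise for $\Phi'_s$ and $q'$. Lemma \ref{lem:cells} and the Cauchy--Schwarz inequality give
\[
\sum_t\|\Phi_t\|^2\ll4^{|S|}q\|f\|^2,\qquad \sum_s\|\Phi_s'\|^2\ll4^{|S|}q'\|f'\|^2.
\]
Let $A_c\colon L^2(L_\alpha)\to L^2(L_\beta)$ be the operator with kernel $\psi(w(x,y)/c)$. This kernel is constant on products of cells, so
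\[
\langle\cT_wf,f'\rangle=w^{-n/2}\sum_{c\in\N^S}\sum_{t,s}\cK_{w,c}(t,s)\langle A_c\Phi_t,\Phi_s'\rangle.
\]
The operator $A_c$ is a tensor product over $p$ and $j$. Each factor has norm at most $p^{\omega/2}$ by Plancherel's theorem. If $\kappa_j\geq0$, then its kernel is $1$ and its norm is $p^{(\omega-\kappa_j)/2}$, because $\vol(\Z_pb_j)=p^{-\nu_j/2}$. Put
\[
P_1=\prod_pp^{\kappa_1^++\kappa_2^+},\quad P_2=\prod_pp^{\kappa_3^++\kappa_4^+},\quad P_3=\prod_pp^{\kappa_5^+},\quad P_0=\prod_pp^{\kappa_1^-+\kappa_2^-}.
\]
Then $\|A_c\|^2\leq w^{n+2}/(P_1P_2P_3)$, and Proposition \ref{prop:sieve} yields
\begin{equation}\label{eqn:block}
|\langle\cT_wf,f'\rangle|^2\ll16^{|S|}\frac{\Xi}{P_1P_2P_3}\|f\|^2\|f'\|^2.
\end{equation}

We now estimate $\Xi$. From $\kappa_1+\kappa_2=2\omega+\nu-\alpha_2-\beta_2$ we get
\[
w^2t_0s_0/n^2=\eta^2P_1/P_0.
\]
The number $r'$ is at most the mean of the terms $j=1,2$ in its definition. Therefore
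\[
2\omega+r'+\nu/2-\alpha_2\leq\kappa_1+\kappa_2+\tfrac12(\kappa_1^-+\kappa_2^-),
\]
so that $w^2q't_0/n\leq\eta P_1P_0^{-1/2}$. By symmetry $w^2qs_0/n$ has the same bound. Next, $2\omega+r+r'\leq2\kappa_j+2\kappa_j^-=2\kappa_j^+$ for $j\leq4$. Taking the mean over $j=3,4$ gives $w^2qq'\leq P_2$. We multiply out $\Xi$ and use $\delta\leq1$ in the mixed terms to obtain
\[
\Xi\leq\eta^2\frac{P_1P_2}{P_0}+2\eta\frac{P_1}{P_0^{1/2}}+\eta^{1/2}\frac{P_1^{1/4}}{P_0^{1/4}}\ll(\eta+\eta^{1/4})^2\,\frac{P_1P_2}{P_0^{1/4}}.
\]
Finally $P_0\geq\prod_pp^{\omega^-}$, and $P_3\geq\prod_pp^{(\omega-\nu)^+}$ because $\kappa_5=\omega-\nu_5$. We insert this into \eqref{eqn:block}. The norm of $\cT_w$ is at most the number of types times the largest norm of a block, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By Lemma \ref{lem:normalized} it suffices to treat normalized lattices, with $E$ in place of $N$. We sum the bound of Proposition \ref{prop:norm} over $w\in U_1$. A prime $p\mid 2E$ contributes the factor
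\[
4\Big(\frac1{p^{1/8}-1}+\nu+1+\frac1{p^{1/2}-1}\Big)\leq4(\nu+15),
\]
which is at most $(\nu+1)^6$ if $\nu\geq1$. For $p\in S_1$ only $\omega<0$ occurs. Hence
\begin{equation}\label{eqn:total}
\sum_{w\in U_1}\|\cT_w\|\ll(\eta+\eta^{1/4})\,\sigma_0(E)^9\prod_{p\in S_1}\frac4{p^{1/8}-1}.
\end{equation}
So $\cT=\sum_{w\in U_1}\cT_w$ is a compact operator. By Proposition \ref{prop:fixed} the map $m\mapsto Q^{n/4}m^*$ embeds $\cD(S_1)\otimes\C$ into the space of fixed vectors of $\cT$. Therefore $\cD(S_1)$ is finite-dimensional, and it is zero unless the left hand side of \eqref{eqn:total} is at least $1$.

Suppose that there is a nonconstant special form of height at most $h$. Then some summand in \eqref{eqn:decomposition} is nonzero. The factors of the product in \eqref{eqn:total} tend to $0$ for $p\to\infty$, so the product is bounded by an absolute constant. Thus $(\eta+\eta^{1/4})\sigma_0(E)^9\gg1$ and hence $\eta\gg\sigma_0(E)^{-36}$. This proves Theorem \ref{thm1}.

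For fixed $h$, Theorem \ref{thm1} bounds the rank and the level of a primitive even lattice with such a form, which leaves finitely many lattices. For each of them the product in \eqref{eqn:total} exceeds a given positive number for only finitely many $S_1$. So $\cD$ is finite-dimensional, and all its elements are fixed by one open subgroup of $\hat G$. This subgroup has finitely many orbits, say $d$, on the union of the $\hat Y_t$ with $t\leq h$. Modulo constants, the special forms of height at most $h$ are then a subgroup of $\Z^d$. The holomorphic ones are its intersection with $\Z_{\geq0}^d$, which is a finitely generated monoid by Gordan's lemma.
\end{proof}

\section{Automorphic products of small height}
In this section we prove Theorem \ref{thm3}. The construction in the first part follows Borcherds' restriction of automorphic products from unimodular lattices (see \cite{Bor95}, Section 16).

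\begin{proof}[Proof of Theorem \ref{thm3}(1)]
The lattice $L+N_*L'$ is even. Let $M$ be a maximal even lattice containing it. Then $M'\subset L'$ and $N_*M'\subset L$. The discriminant form of $M$ is anisotropic and hence generated by at most three elements. Let $a=\lceil(n+2)/24\rceil$. Since $24a+2-n\geq4$, Corollary 1.10.2 in \cite{Nik80} gives a positive definite even lattice $K$ of rank $24a+2-n$ whose discriminant form is the negative of that of $M$. If $\theta_K$ is its vector-valued theta series, then $\theta_K/\Delta^a$ is a weakly holomorphic modular form of weight $1-n/2$ for $\bar\rho_M$. Its coefficients are nonnegative integers and the constant term of its zero component is positive. By \cite{Bor98}, Theorem 13.3, it lifts to a holomorphic automorphic product of positive weight whose zeros are of the form $\lambda^\perp$ with $\lambda\in M'$ and $0<Q(\lambda)\leq a$. For such $\lambda$ the number $h=N_*\lambda^2\leq2aN_*$ is an integer, and $h\sigma_\lambda(x)=hx-2(x,\lambda)N_*\lambda\in L$ for all $x\in L$.
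\end{proof}

For the second part we use the valence formula, as in \cite{Dit19}. Proposition \ref{prop:vanishing} takes the place of Bruinier's converse theorem.

\begin{proof}[Proof of Theorem \ref{thm3}(2)]
As $N$ is squarefree, $n$ is even and $L_p=K_0\oplus K_1(p)$ with even unimodular $\Z_p$-lattices $K_0$ and $K_1$. Passing from $L$ to $(L'\cap p^{-1}L)(p)$ exchanges $K_0$ and $K_1$. This does not change $N_0$. It does not change heights either, because $h\sigma_\lambda$ is self-adjoint and thus preserves $L_p$ if and only if it preserves $L_p'$. So we can assume that $K_0$ has rank at least $n/2+1\geq3$. Then every $L_p$ splits a hyperbolic plane. Let $h=h(\Psi)$. Replacing $\Psi$ by a product of translates, we can also assume that it is modular for $O(L)^+$. Its multiplicities then give a nonzero function $m\geq0$ in $\cD(\emptyset)$.

Let $\varphi$ be as in Lemma \ref{lem:principal}, and let $\bar m$ and $\bar\varphi$ be the averages of $m$ and $\varphi$ over $O(L_S)$. Then $\bar m\neq0$, and $\bar m$ gives the multiplicities of $Z(\bar\varphi)$. The action of $O(L_S)$ commutes with the Weil representation, so Proposition \ref{prop:vanishing} for $\varphi$ implies $R_{\bar\varphi}=0$.

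By Witt's theorem over local rings (see \cite{Kne02}, Section 4), $O(L_p)$ is transitive on the vectors $x\in L_p$ of given norm with $(x,L_p)=\Z_p$. Applying this to $L_p$ and to $L_p'(p)$ we see that $\bar m(x)$ depends only on $Q(x)$ and $\ord(x)$. Because of the hyperbolic planes, every pair $(t,\gamma)$ with $\gamma\in L'/L$ and $0<t=Q(\gamma)\bmod1$ is represented by a primitive vector of $L_S'$. We may therefore write $\bar m(t,\gamma)$ and define a principal part for $L$ by
\[
\varphi'_t(\gamma)=\sum_{j\geq1}\mu(j)\bar m(j^2t,j\gamma).
\]
It vanishes unless $\ord(\gamma)t\leq h$, and $Z(\varphi')=Z(\bar\varphi)\neq0$. Proposition \ref{prop:vanishing}, applied to $\varphi'-\bar\varphi$ and the constant form $1$, gives $R_{\varphi'}=0$. For the coefficients of $g_{\varphi'}$ this says that $\sum_{j\in\N_S}j^{-n}b(j^2t,j\gamma)=0$ for all $(t,\gamma)$. By M\"obius inversion $g_{\varphi'}=0$. By Theorem \ref{thm:Bruinier}(1) there is a weakly holomorphic modular form $F\neq0$ of weight $1-n/2$ for $\bar\rho_L$ such that each $F_\gamma$ has a pole of order at most $h/\ord(\gamma)$ at $\infty$.

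Let $D_p$ be the $p$-part of $L'/L$. The representation $\bar\rho_L$ factors through $\SL_2(\Z/N\Z)$ and is the tensor product of the representations of $\SL_2(\Z/p\Z)$ on $\C[D_p]$. The upper triangular matrices fix the line through $\e_0\in\C[D_p]$. The translates of $\e_0$ by coset representatives are $p+1$ unit vectors whose mutual inner products have absolute value $p^{-n_p/2}$. If $p\mid N_0$, then any $p$ of them have a strictly diagonally dominant Gram matrix. So the inner products with these vectors map $\C[D_p]$ onto a subspace of codimension at most $1$ in $\C^{p+1}$. It follows that $\C[D_p]$ is spanned by vectors that are orthogonal to all but at most two of the translates. We can thus choose $\mathfrak{v}=\bigotimes_{p\mid N}\mathfrak{v}_p$, with $\mathfrak{v}_p$ of this kind for $p\mid N_0$, such that $f=\langle F,\mathfrak{v}\rangle\neq0$.

Let $A\in\SL_2(\Z/N\Z)$, and let $d(A)$ be the product of the primes $p\mid N_0$ for which $\mathfrak{v}_p$ is orthogonal to the translate of $\e_0$ by $A$. Then $\bar\rho_L(A)^{-1}\mathfrak{v}$ is supported on elements whose order is divisible by $d(A)$. So $f|_{1-n/2}A=\langle F,\bar\rho_L(A)^{-1}\mathfrak{v}\rangle$ has a pole of order at most $h/d(A)$. The product of these functions over all $A$ is a nonzero weakly holomorphic modular form for $\SL_2(\Z)$ of weight $(1-n/2)|\SL_2(\Z/N\Z)|$. The valence formula now gives
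\[
\frac{n-2}{24}\leq\frac1{|\SL_2(\Z/N\Z)|}\sum_A\frac h{d(A)}\leq h\prod_{p\mid N_0}\Big(\frac2{p+1}+\frac{p-1}{p(p+1)}\Big)\leq h\prod_{p\mid N_0}\frac3{p+1}.\qedhere
\]
\end{proof}

\end{document}
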